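\documentclass[10pt, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsfonts, mathrsfs, amsthm}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[a4paper,includeheadfoot,margin=2.54cm]{geometry}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imm}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
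\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title[Uniform Jordan bounds for bimeromorphic automorphisms]{Uniform Jordan bounds for groups of bimeromorphic automorphisms of compact K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler space of dimension $n$ and let $S$ be its maximal quotient of general type. We show that every finite group of bimeromorphic automorphisms of $X$ has a normal nilpotent subgroup of class at most $n-\dim S$ and index at most $c(n)\vol(S)$. The bound on the class and the linear dependence on the volume are optimal. For non-uniruled threefolds of irregularity zero the subgroup can be taken abelian.
\end{abstract}

\maketitle

\section{Introduction}

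Jordan proved that a finite subgroup of $\mathrm{GL}_n(\CC)$ has a normal abelian subgroup whose index is bounded in terms of $n$. After Popov \cite{Pop11}, a group whose finite subgroups obey such a bound is called \emph{Jordan}, and the least bound is its \emph{Jordan constant}.

For a complex projective variety $X$ the group $\Bir(X)$ is Jordan if $X$ is a rational surface \cite{Ser09}, if $X$ is rationally connected \cite{PS16, Bir21}, or if $X$ is not uniruled \cite{PS14}. It is not Jordan for the product of $\PP^1$ and an elliptic curve \cite{Zar14}, but Guld \cite{Gul20} showed that the property always holds once nilpotent subgroups of class two are allowed. In the K\"ahler setting, Kim \cite{Kim18} treated biholomorphic automorphisms. Prokhorov and Shramov \cite{PS21} treated the group $\Bim(X)$ of bimeromorphic automorphisms for threefolds with $\kappa(X)\geqslant 0$ and irregularity $q(X)>0$. Golota settled the case $q(X)=0$ as well.

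\begin{theorem}[{\cite[Theorem 1.2]{Gol21}}]\label{Golota}
If $X$ is a non-uniruled compact K\"ahler threefold, then $\Bim(X)$ is Jordan.
\end{theorem}

By \cite[Theorem 5.2]{Gol21} and the recent construction of K\"ahler minimal models \cite{OAI26a, HW26a, HL26}, this now holds in every dimension. However, the constant depends on $X$ in an unspecified way. Much more is known at the two ends of the classification. For rationally connected varieties the Jordan constant is bounded in terms of the dimension \cite{PS16, Bir21}. For $n$-folds of general type, Hacon, McKernan and Xu \cite[Theorem 1.1]{HMX13} proved that
\begin{equation}\label{HMX}
|\Bir(X)|\leqslant c(n)\vol(X),
\end{equation}
where $\vol(X)$ is the volume of the canonical class of a smooth model.

Our aim is a bound of this kind for all compact K\"ahler spaces. A \emph{quotient of general type} of $X$ is a dominant meromorphic map to a variety of general type of positive dimension. All such maps factor through a single fibration $X\dashrightarrow S(X)$, where $S(X)$ is of general type or a point (Construction \ref{Core}). The volume of a point is $1$.

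\begin{theorem}\label{Main}
For every $n$ there is a constant $c(n)$ with the following property. Let $X$ be a compact K\"ahler space of dimension $n$. Then every finite subgroup of $\Bim(X)$ has a normal nilpotent subgroup of class at most $n-\dim S(X)$ and of index at most $c(n)\vol(S(X))$.

In particular, if $X$ has no quotient of general type, the index is bounded in terms of $n$ alone.
\end{theorem}

The last assertion covers rationally connected manifolds, manifolds of Kodaira dimension or algebraic dimension zero, and all special manifolds in the sense of \cite{Cam04}. It also covers all iterated fibrations with such fibres, whose plurigenera can be arbitrarily large.

The class cannot be lowered in any dimension, even for non-uniruled projective varieties (Example \ref{Sharp}). So the abelian subgroups of Theorem \ref{Golota}, and the subgroups of class two of \cite{Gul20}, do not satisfy such a bound in general. The linear growth in the volume is optimal, and the K\"ahler assumption is necessary (Remark \ref{Other}). In the case of Theorem \ref{Golota} that was left open in \cite{PS21}, we do bound the Jordan constant itself.

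\begin{theorem}\label{Three}
There is an absolute constant $c$ such that for every non-uniruled compact K\"ahler threefold $X$ with $q(X)=0$ the Jordan constant of $\Bim(X)$ is at most $c\vol(S(X))$.
\end{theorem}

Theorem \ref{Main} also applies to groups of deck transformations.

\begin{corollary}\label{Pi}
Let $X$ be a compact K\"ahler manifold of dimension $n$, no finite \'etale cover of which has a quotient of general type. Then the profinite completion of $\pi_1(X)$ has an open nilpotent subgroup of class at most $n$ and index at most $c(n)$.
\end{corollary}

For special manifolds, $\pi_1(X)$ is virtually abelian by \cite{OAI26c}; the point here is the weaker hypothesis and the uniform index.

We argue by induction, using an equivariant fibration with the smallest possible fibres. There are three kinds of fibres.
\begin{itemize}
\item Fano fibres are handled as in \cite{PS16, Gul20}.
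\item For abelian fibres we bound torsion sections over any base without quotients of general type (Theorem \ref{Torsion}). The curvature argument is in the style of Nadel \cite{Nad89}; see also \cite{BT18, Bru20}. Playing theta functions at degenerate fibres against a zero estimate goes back to David \cite{Dav93}. Over curves this is the geometric torsion conjecture, of which, to our knowledge, Looper and Yap \cite{LY26} have announced a proof by a related method.
\item For the remaining Calabi--Yau fibres we study Seshadri constants of diagonal quotients $Y^t/H$ (Section \ref{CYsection}). As far as we know, this strategy, including the stabilization of degrees as $t$ grows, originates in the work on index one covers in \cite{OAI26b}.
\end{itemize}
No result of \cite{LY26} or \cite{OAI26b} is used. We do use the classification of finite simple groups, and two results from recent preprints, stated as Theorems \ref{MMP} and \ref{HW}. These preprints are not needed for projective varieties of dimension at most three. Our constants are not explicit.

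\section{Generalities on finite groups}

A quantity is \emph{bounded} if it is bounded in terms of the dimension or, in this section, in terms of the bounds in the hypotheses. The \emph{rank} of a finite group is the least $r$ such that all its subgroups are generated by $r$ elements. We use the following facts freely.
\begin{itemize}
\item Finite subgroups of $\mathrm{GL}_n(\ZZ)$ have bounded order (Minkowski).
\item If the abelian subgroups of a finite group have bounded rank, so does the group. For $p$-groups, apply \cite[Lemma 5]{Ros65} to a maximal normal abelian subgroup; the general case follows by \cite{Gur89}.
\item In a group of bounded rank, a subgroup of bounded index contains a characteristic subgroup of bounded index, namely the intersection of all subgroups of that index.
\end{itemize}

\begin{lemma}\label{Extension}
Let $A\subset G_0$ be normal subgroups of a finite group $G$ of bounded rank. Suppose that $[G_0:A]$ is bounded, that the centralizer of $A$ in $G$ has bounded index, and that $G/G_0$ has a nilpotent subgroup of class at most $k$ and bounded index. Then $G$ has a nilpotent subgroup of bounded index and class at most $k+1$. If $A$ is trivial, the class can be taken at most $k$.
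\end{lemma}

\begin{proof}
Let $A$ be trivial. Passing to a subgroup of bounded index, we may assume that $G_0$ is central and $G/G_0$ has class at most $k$. The commutator of length $k+1$ is then multiplicative in each argument, with values in $G_0$. So it vanishes on the subgroup generated by $[G,G]$ and the $|G_0|$-th powers, which has bounded index. In general, apply this to $G/A$ and intersect the preimage of the resulting subgroup with the centralizer of $A$.
\end{proof}

\begin{lemma}\label{Critical}
A finite solvable group $G$ of bounded rank whose characteristic abelian subgroups have bounded order is itself of bounded order.
\end{lemma}

\begin{proof}
Let $P$ be a nontrivial Sylow $p$-subgroup of the Fitting subgroup. By \cite[Theorem 5.3.11]{Gor80} it has a characteristic subgroup $C$ such that $C/Z(C)$ is elementary abelian and the centralizer of $C$ in $P$ is $Z(C)$. Since $|Z(C)|$ is bounded, so are $p$, $|C|$ and $|P|$. Thus the Fitting subgroup has bounded order. It contains its centralizer in $G$, so $|G|$ is bounded.
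\end{proof}

\begin{lemma}\label{Solvable}
Let $G$ be a finite group of bounded rank, all of whose solvable subgroups have nilpotent subgroups of bounded index. Then the solvable radical $R$ of $G$ has bounded index.
\end{lemma}

\begin{proof}
A solvable subquotient of $G$ is the image of a solvable subgroup: in a minimal subgroup mapping onto it, the kernel lies in the Frattini subgroup. So solvable subquotients have nilpotent subgroups of bounded index. By the classification, a non-abelian simple group of bounded rank and large order is of Lie type over a large field. It therefore involves $\mathrm{PSL}_2(q)$ or $\mathrm{Sz}(q)$ with $q$ large. The Borel subgroups of these groups are solvable Frobenius groups, whose nilpotent subgroups have index at least $(q-1)/2$. Hence the non-abelian simple subquotients of $G$ have bounded order. The socle of $G/R$ is a product of boundedly many of them, and $G/R$ acts faithfully on it.
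\end{proof}

\section{Compact K\"ahler spaces and their minimal models}

Complex spaces are irreducible and reduced. A \emph{fibration} is a dominant meromorphic map with irreducible general fibres. A \emph{Calabi--Yau space} is a normal compact K\"ahler space with canonical singularities and $K\sim_\QQ 0$.

\begin{theorem}[{\cite[Theorem 1.1]{HL26}, \cite{HW26a}, based on \cite{OAI26a}}]\label{MMP}
A compact K\"ahler klt pair with rational boundary admits a bimeromorphic contraction to a compact K\"ahler good minimal model or Mori fibre space.
\end{theorem}

\begin{corollary}\label{GMMP}
Let $X$ be a compact K\"ahler manifold and let $G\subset\Bim(X)$ be finite.
\begin{enumerate}
\item There are a K\"ahler model $X'$ of $X$ with canonical singularities, on which $G$ acts biholomorphically, and an equivariant holomorphic fibration $X'\to B$ onto a normal compact K\"ahler space, as follows. If $X$ is uniruled, the general fibre is a Fano variety of positive dimension. Otherwise $B$ is projective and a multiple of $K_{X'}$ is the pullback of an ample line bundle.
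\item Let $X$ be projective and non-uniruled, with an equivariant fibration to a projective $G$-variety $B$. Then $X$ has a projective $G$-model $X'\to B$ with canonical singularities and $K_{X'}$ semiample over $B$.
\end{enumerate}
\end{corollary}

\begin{proof}
Resolving equivariantly the closure of the image of $x\mapsto(gx)_{g\in G}$, we may assume that $G$ acts biholomorphically. Then $K_X$ is the pullback of $K_W+\Delta$ for a klt pair on $W=X/G$. Let $(W',\Delta')$ be given by Theorem \ref{MMP}, and let $X'\to W'$ be the finite part of the Stein factorization of $X\dashrightarrow W'$. Since $W\dashrightarrow W'$ extracts no divisors, $K_{X'}$ is the pullback of $K_{W'}+\Delta'$. On a common resolution the pullback of $K_X$ dominates that of $K_{X'}$, so $X'$ is canonical. The fibration is obtained from that of $W'$ by Stein factorization. For (2) use a good minimal model over $B/G$. It exists by \cite[Theorem 2.12]{HX13}, because the very general fibre has one.
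\end{proof}

\begin{lemma}\label{Factor}
Fano varieties with canonical singularities and Calabi--Yau spaces have no quotient of general type. If the very general fibres of a fibration $X\dashrightarrow B$ have no quotient of general type, then every quotient of general type of $X$ factors through $B$.
\end{lemma}

\begin{proof}
The Fano varieties are rationally connected, and for Calabi--Yau spaces see \cite[Theorem 5.1]{Cam04}. A subvariety through a very general point of a variety of general type is of general type or a point. So the image of a very general fibre is a point.
\end{proof}

The following standard fibration is known as the Lang map, or the weak core.

\begin{construction}\label{Core}
Apply Corollary \ref{GMMP}(1) with trivial $G$ to a resolution of $X$, then to a resolution of $B$, and so on. The dimension drops until we reach a variety $S(X)$ which is of general type or a point. By Lemma \ref{Factor}, every quotient of general type of $X$ factors through $S(X)$. Hence $S(X)$ is unique up to birational equivalence, and $\Bim(X)$ acts on it. By the same lemma, the very general fibre of $X\dashrightarrow S(X)$ has no quotient of general type.
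\end{construction}

To pass to projective varieties we use algebraic approximation.

\begin{theorem}[{\cite[Theorem 1.4]{HW26b}}]\label{HW}
Let $W\to T$ be a surjective morphism with connected fibres from a compact K\"ahler space with canonical singularities to a normal projective variety. Suppose that a multiple of $K_W$ is the pullback of a line bundle. Then $W$ has a locally trivial deformation $\mathscr W\to D$ over a smooth germ, with projective fibres arbitrarily close to $W$, such that $W\to T$ extends to $\mathscr W\to T$.
\end{theorem}

\begin{proposition}\label{Approx}
Let $X$ be a non-uniruled compact K\"ahler manifold without quotients of general type. Then every finite $G\subset\Bim(X)$ acts faithfully on a projective manifold $X_1$ of the same dimension without quotients of general type. If $q(X)=0$, then $q(X_1)=0$.

Moreover, $X_1$ has an equivariant fibration whose general fibre is birational to a Calabi--Yau variety, of positive dimension if $\dim X>0$.
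\end{proposition}

\begin{proof}
Replace $X$ by the model $f\colon X\to B$ of Corollary \ref{GMMP}(1). Let $P=\PP(\CC\oplus\CC[G]^{\oplus|G|})$. It has a $G$-fixed point $o$, and the fixed locus of every $g\neq1$ is a union of linear subspaces of codimension at least $|G|$. Put $W=(X\times P)/G$ and $T=(B\times P)/G$.

A divisor over $W$ has log discrepancy $a/e$, where $a$ is the log discrepancy of a divisor over $X\times P$ and $e$ is the order of its inertia group. If $e>1$, the centre lies over one of the above subspaces, so $a\geqslant|G|\geqslant e$. Hence $W$ is canonical, and Theorem \ref{HW} applies to $W\to T$.

Let $\mathscr Y\to\mathscr W$ be the normal $G$-cover obtained by pulling back $B\times P\to T$. It is \'etale in codimension one, hence over the smooth locus. As $\mathscr W$ is locally a product with $D$, so is $\mathscr Y$. Thus $\mathscr Y$ is a locally trivial deformation of $X\times P$, with an equivariant map to $B\times P$. The map to $P$ is the projection on the central fibre, so it can serve as the $P$-coordinate in the local trivializations. Its fibre $\mathscr X$ over $o$ is therefore a locally trivial $G$-equivariant deformation of $X$ over $B$.

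Choose a projective fibre $X_s$ close to $X$. It has canonical singularities, $G$ acts faithfully on it, and $q(X_s)\leqslant q(X)$. For general $b\in B$ the map $\mathscr X\to B\times D$ is flat along $f^{-1}(b)$, and a multiple of $K_{\mathscr X/D}$ is topologically trivial near $f^{-1}(b)$. Hence the nearby fibres are connected, with numerically trivial canonical class. So the general fibre of $X_s\to B$ is a Calabi--Yau variety. It has positive dimension if $X$ does, because $X$ is not of general type. Since $B$ has no quotient of general type, neither has $X_s$. Take an equivariant resolution.
\end{proof}

\begin{remark}\label{Relative}
The proof of Corollary \ref{GMMP}(2) only uses that the general fibre of $X\dashrightarrow B$ is not uniruled.
\end{remark}

\section{Torsion points of abelian varieties over function fields}

\begin{theorem}\label{Torsion}
Let $B$ be a projective variety without quotients of general type, and let $J$ be an abelian variety of dimension $g$ over $K=\CC(B)$. Let $J_0\subset J$ be the largest constant abelian subvariety. Then for every finite subgroup $\Gamma\subset J(K)$ the index $[\Gamma:\Gamma\cap J_0]$ is bounded in terms of $g$.
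\end{theorem}

For a polarized abelian variety $(J,\lambda)$ and even $m$, let $L^m$ be the $(m/2)$-th power of the pullback of the Poincar\'e bundle by $(1,\lambda)$. It has class $m\lambda$ and is defined over the ground field. We call $\Gamma$ \emph{$m$-dense} if no nonzero section of $L^m$ vanishes on $\Gamma$.

Let $\Lambda$ be a lattice of rank $2g$ with a nondegenerate integral alternating form of Pfaffian at most $d$. The Siegel space $\HH$ parametrizes the complex structures which make $\Lambda_{\mathbb R}/\Lambda$ a polarized abelian variety. It carries the invariant K\"ahler form $\omega=-i\partial\bar\partial\log\det\Imm\tau$. For a finite subgroup $\Gamma\subset\Lambda_{\mathbb R}/\Lambda$, let $\Pi\subset\mathrm{Sp}(\Lambda)$ be its pointwise stabilizer.

\begin{lemma}\label{Theta}
For all positive integers $g,d,M$ there is an even $m$ with the following property. For all $\Lambda$ and $\Gamma$ as above there is a $\Pi$-invariant function $\varphi\colon\HH\to[-\infty,\infty)$ such that:
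\begin{enumerate}
\item $\varphi-\log\det\Imm\tau$ is plurisubharmonic or identically $-\infty$;
\item if $\Gamma$ is $m$-dense at $\tau$, then $\varphi(\tau)$ is finite and $\tau$ has trivial stabilizer in $\Pi$;
\item if $\tau(t)$ is a multivalued holomorphic map from a punctured disc to $\HH$ with monodromy $\gamma\in\Pi\setminus\{1\}$, then $\varphi(\tau(t))\leqslant M\log|t|+O(1)$ as $t\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: construction.} There are boundedly many unimodular lattices $\Lambda'\supset\Lambda$ in $\Lambda_{\mathbb R}$. Fix one, with a symplectic basis, and write the image of $P\in\Gamma$ in $\CC^g/(\tau\ZZ^g+\ZZ^g)$ as $\tau x+y$ with $x,y\in\QQ^g$. Write $Q[z]=z^{T}Qz$ and $r=m^g$. The theta functions of level $m$, indexed by $a\in\frac1m\ZZ^g/\ZZ^g$, form an orthogonal basis of $H^0(L^m)$. Their squared $L^2$-norms are $\det(2m\Imm\tau)^{-1/2}$, and their values at $P$ in a unitary frame are
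$$\theta_{a,P}(\tau)=\sum_{z\in a+\ZZ^g}\exp\bigl(\pi i m\,\tau[z+x]+2\pi i m\,z^Ty\bigr).$$
Choose a weight $k$ such that a basis $F_1,\dots,F_l$ of the cusp forms of weight $k$ for $\mathrm{Sp}_{2g}(\ZZ)$ has no common zero on $\HH$. This is possible because the Hodge bundle is ample on the Satake compactification. Put
$$u=\frac1r\log\det\Bigl(\sum_{P\in\Gamma}\theta_{a,P}\overline{\theta_{b,P}}\Bigr)_{a,b}+\frac12\log\det\Imm\tau,\qquad v=\frac1{2k}\log\sum_i|F_i|^2+\frac12\log\det\Imm\tau.$$
Up to a constant, $ru$ is the logarithm of the determinant of the Hermitian form $\sum_P\|s(P)\|^2$ relative to the $L^2$-norm. So neither $u$ nor $v$ depends on the symplectic basis. Let $\varphi$ be the average of $u+v$ over all $\Lambda'$. It is $\Pi$-invariant, and finite where $\Gamma$ is $m$-dense. The determinant in $u$ is the sum of the squared absolute values of the $r\times r$ minors of $(\theta_{a,P})$, which gives (1).

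Suppose that $\gamma\in\Pi\setminus\{1\}$ fixes a point of $\HH$. Let $Z\subset\Lambda_{\mathbb R}/\Lambda'$ be the image of the fixed locus of $\gamma$ on $\Lambda_{\mathbb R}/\Lambda$. It is an algebraic subgroup of codimension $c\geqslant1$ containing the image of $\Gamma$. Elements of finite order in $\mathrm{Sp}(\Lambda)$ form finitely many conjugacy classes, so
\begin{equation}\label{Fix}
h^0(Z,L^m)\leqslant\delta m^{g-c},\qquad\delta=\delta(g,d).
\end{equation}
For $m>\delta$ this is less than $r$, which completes (2).

We turn to (3). By Borel's monodromy theorem there is $e=e(g,d)$ such that $\gamma^e$ is unipotent and preserves every $\Lambda'$. Put $t=s^e$ and $j=eM$. It suffices to prove $u+v\leqslant j\log|s|+O(1)$ for each $\Lambda'$.

\emph{Step 2: the case $\gamma^e=1$.} The map $\tau(s)$ extends to $s=0$, and $\gamma$ fixes $\tau(0)$. We obtain a family $\mathscr J$ of principally polarized abelian varieties over the disc. The points of $\Gamma$ give sections which meet the central fibre inside $Z$. The conormal bundle of $Z$ in $\mathscr J$ is an iterated extension of $c+1$ trivial line bundles. So for $m\geqslant2\delta j$, inequality \eqref{Fix} gives
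$$h^0(\mathscr J,L^m\otimes\OO/I_Z^j)\leqslant j^{c+1}\delta m^{g-c}\leqslant rj/2.$$
Evaluation at any $r$ of the sections is an $r\times r$ matrix over $\CC\{s\}$, and modulo $s^j$ it factors through this space. Its cokernel therefore has length at least $rj/2$. Hence every minor vanishes to order at least $rj/2$, and $u\leqslant j\log|s|+O(1)$. The function $v$ is bounded above.

\emph{Step 3: the case $\gamma^e\neq1$.} By the standard description of semistable degenerations, in a suitable symplectic basis
$$\tau(s)=\frac{\log s}{2\pi i}N+\tau_0(s).$$
Here $N\neq0$ is an integral positive semidefinite matrix, $\tau_0$ is holomorphic at $0$, and $\Imm\tau_0(0)$ is positive on $\ker N$. With $\rho=-\frac1{2\pi}\log|s|$, we get $\Imm\tau\geqslant(\rho-\rho_0)N+\eta I$ for some $\rho_0,\eta>0$ and all small $s$. In particular $u,v\leqslant O(\log\rho)$. Let $\ell=N[z_0]$ be the least positive value of $N$ on $\ZZ^g$.

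The Fourier expansion of a cusp form runs over positive definite half-integral matrices $T$. In a basis in which $T$ is Minkowski reduced, $T\geqslant c_0I$ with $c_0=c_0(g)>0$. So $\tr(TN)\geqslant c_0\ell$, and
\begin{equation}\label{Wide}
v\leqslant(c_0\ell/k)\log|s|+O(\log\rho).
\end{equation}

Since $\gamma^e$ fixes $P$, we have $Nx\in\ZZ^g$. For $z\in a+\ZZ^g$, the Cauchy--Schwarz inequality gives
$$N[z+x]\geqslant\mu_a:=\operatorname{dist}(z_0^TNa,\ZZ)^2/\ell.$$
Thus $|\theta_{a,P}|^2=O(|s|^{m\mu_a})$. If $m>\ell$, the homomorphism $a\mapsto z_0^TNa\in\QQ/\ZZ$ is nonzero at $z_0/m$. Then $\mu_a\geqslant1/(16\ell)$ for at least a third of the indices $a$, and Hadamard's inequality gives
\begin{equation}\label{Narrow}
u\leqslant\frac m{48\ell}\log|s|+O(\log\rho).
\end{equation}
Choose $\ell_0>kj/c_0$, and then $m>48\ell_0j$. We conclude by \eqref{Wide} if $\ell\geqslant\ell_0$, and by \eqref{Narrow} otherwise.
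\end{proof}

\begin{proposition}\label{Constant}
For all $g,d$ there is an even $m=m(g,d)$ with the following property. Let $K$ be as in Theorem \ref{Torsion}. A $g$-dimensional abelian variety over $K$ with a polarization of Pfaffian at most $d$ and an $m$-dense finite subgroup $\Gamma$ of $K$-points is constant.
\end{proposition}

\begin{proof}
The metric $\omega$ has nonpositive bisectional curvature, and its holomorphic sectional curvature is bounded above by a negative constant. Both properties pass to submanifolds. So there is $\kappa=\kappa(g)>0$ such that $\mathrm{Ric}\leqslant-2\kappa\omega$ on every complex submanifold of $\HH$. Apply Lemma \ref{Theta} with $M\geqslant2/\kappa$.

The abelian variety defines a rational map from $B$ to the quasi-projective variety $\Pi\backslash\HH$. Let $B'$ be a smooth projective model of its image, and suppose that $b=\dim B'>0$. By (2), on a dense Zariski open set $U\subset B'$ the map lifts to a multivalued immersion into $\HH$ with monodromy in $\Pi$, along which $\varphi\not\equiv-\infty$. Let $\Psi$ be the density of $\omega^b$ in local coordinates of $B'$. The functions $\psi=\log\Psi+\kappa\varphi$ are the weights of a singular metric on $K_U$, and $i\partial\bar\partial\psi\geqslant\kappa\omega$.

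Consider a general point of a divisor $\{t=0\}$ in $B'\setminus U$. If the local monodromy is trivial, the map to $\HH$ extends and $\psi$ is bounded above. Otherwise $\Psi=O(|t|^{-2})$ by the Ahlfors--Schwarz lemma, so by (3) the function $\psi$ is bounded above on each transversal punctured disc. By the maximum principle the bound is locally uniform. Hence $\psi$ extends as a plurisubharmonic function in codimension one, and so everywhere.

Thus $K_{B'}$ has a positive curvature current which dominates a K\"ahler form on $U$. By \cite[Theorem 1.2]{Bou02} it is big, contrary to the assumption on $B$. So $B'$ is a point. The period is constant, and the monodromy is trivial by (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Torsion}]
A quotient of a constant abelian variety is constant. So we may replace $J$ by $(J\times J^\vee)^4$, which has a principal polarization $\lambda$ by Zarhin's trick. We prove, by induction on $g$, a bound in terms of $g$ and the Pfaffian $d$ of an arbitrary polarization $\lambda$. The case $g=0$ is trivial. Let $m=m(g,d)$. If $\Gamma$ is $m$-dense, then $J=J_0$.

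Otherwise $\Gamma$ lies in a divisor $D\in|L^m|$ defined over $K$. Put $Z=\bigcap_{P\in\Gamma}(D+P)$. Its stabilizer $H=\bigcap_{z\in Z}(Z-z)$ is an algebraic subgroup defined over $K$, and $\Gamma\subset H\subset D$. It is an intersection of translates of $D$. The sum of the numbers $(m\lambda)^{\dim V}\cdot V$ over the components $V$ of a closed set does not increase when we intersect with such a translate. So the number of components of $H$ and the degree of $H^0$ are at most $m^g(\lambda^g)$. Apply the inductive hypothesis to $\Gamma\cap H^0\subset H^0$.
\end{proof}

\section{Abelian groups acting on Calabi--Yau varieties}\label{CYsection}

In this section varieties are complex projective. Each carries an ample line bundle $L$, which we restrict to subvarieties and pull back to finite covers. A point is \emph{very general} if it is generic over a countable algebraically closed field $k$ over which the data at hand are defined. The group $\Aut(\CC/k)$ permutes such points transitively. For a very general point $x$ of an $n$-fold $V$ put
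$$\eps(V)=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC},\qquad w(V)=\sup\Bigl\{\frac{\ord_xs}m\Bigm|0\neq s\in H^0(V,mL)\Bigr\}.$$
Counting sections gives $L^n\leqslant w(V)^n$. By \cite[Section 5.1]{Laz04}, $L^d\cdot Z\geqslant\eps(V)^d$ for every $d$-dimensional $Z\ni x$. Moreover, if $R<\eps(V)$, then $mL$ generates jets of order $\lfloor Rm\rfloor$ at $x$ for $m\gg0$.

An \emph{$r$-curve at $x$} is an irreducible curve with $L\cdot C<r\mult_xC$. A fibration $V\dashrightarrow T$ is \emph{intrinsic} if the subfield $\CC(T)$ is preserved by every automorphism of the scheme $V$ which preserves $L$, whether $\CC$-linear or not. The next lemma follows the method of \cite{EKL95, HK03}.

\begin{lemma}\label{Gap}
Let $F$ be the fibre of an intrinsic fibration of $V$ through a very general point $x$. Suppose that $\eps(F)<r$ and $w(F)>2^{\dim F}r$. Then $V$ has an intrinsic fibration whose fibre $Z$ through $x$ is a proper subvariety of $F$ containing all $r$-curves of $F$ at $x$. Moreover, for some $m$, the variety $Z$ is a component of the base locus of a subsystem of $|mL|_F|$ whose members have multiplicity at least $mr$ along $Z$.
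\end{lemma}

\begin{proof}
We work on $F$, over a field $k'$ over which $F$ is defined and $x\in F$ is generic. Let $B_a(x)$ be the common zero locus of all $s\in H^0(F,mL)$, $m\geqslant1$, with $\ord_xs>ma$. We claim that for every $k'$-generic point $y\in B_a(x)$,
\begin{equation}\label{Diff}
\ord_ys\geqslant\ord_xs-ma\quad\text{for all }s\in H^0(F,mL).
\end{equation}
The sections of order at least $\mu$ at $x$ are spanned by sections $\sigma(x,\cdot)$, where $\sigma$ is defined over $k'$ on $U\times F$ for an open $U\subset F$, and vanishes to order $\mu$ along the diagonal. A derivative of $\sigma$ of order less than $\mu-ma$ in the first variable gives a section of order greater than $ma$ at $x$. So it vanishes at $(x,y)$, and hence on the $k'$-closure $T$ of this point. As $T$ dominates the second factor, the directions of the first factor span its normal space at $(x,y)$. Hence $\sigma$ has order at least $\mu-ma$ along $T$. This proves \eqref{Diff}, and in particular $B_a(y)\subset B_{2a}(x)$.

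For $r\leqslant a\leqslant2^{\dim F}r$, the set $B_a(x)$ is proper and contains the $r$-curves at $x$. Take the first $a=2^ir$ such that $B_a(x)$ and $B_{2a}(x)$ have the same dimension at $x$; then $i<\dim F$. Let $Z\ni x$ be a common component of this dimension, and let $y\in Z$ be generic over $\overline{k'(x)}$. Near $y$ we have $B_a(y)\subset B_{2a}(x)=Z$. Since $x$ and $y$ are conjugate, the dimensions agree, and $B_a(y)=Z$ near $y$.

Consequently $B_a(x)$ has a unique component $Z(x)$ through $x$, and $Z(y)=Z(x)$ for very general $y\in Z(x)$. The assignment $x\mapsto Z(x)$ commutes with automorphisms of $V$ preserving $L$, in particular with $\Aut(\CC/k)$. So it is a rational map to the Chow variety, and it is an intrinsic fibration with fibres $Z(x)$. For suitable $m$ the sections of $mL$ of order greater than $2ma$ at $x$ cut out $B_{2a}(x)$. By \eqref{Diff} they have order at least $ma$ along $Z$.
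\end{proof}

The rational functions on $V$ which are constant on all $r$-curves at very general points form a subfield, algebraically closed in $\CC(V)$. It defines an intrinsic fibration, whose very general fibres we call \emph{$r$-leaves}.

\begin{corollary}\label{Leaves}
If $r>\eps(V)$, an $r$-leaf $F$ has dimension $d\geqslant1$ and $L^d\cdot F\leqslant(2^dr)^d$. A surjective morphism $\pi\colon(V,L)\to(V',L')$ with $L-\pi^*L'$ nef maps $r$-leaves into $r$-leaves.
\end{corollary}

\begin{proof}
If $w(F)>2^dr$, Lemma \ref{Gap} gives more functions which are constant on the $r$-curves. For the second claim, if a curve $C$ maps onto a curve $C'$ with degree $e$, then $eL'\cdot C'\leqslant L\cdot C$ and $\mult_xC\leqslant e\mult_{\pi(x)}C'$. So $r$-curves map to $r$-curves or points.
\end{proof}

From now on $Y$ is a Calabi--Yau variety of dimension $n\geqslant1$, the group $H\subset\Aut(Y)$ is finite abelian, and $L$ is ample on $V=Y/H$. We call $V$ \emph{primitive} if, for every intrinsic fibration of $V$ with general fibre $Z$ of dimension $0<\dim Z<n$, the components of the preimage of $Z$ in $Y$ are of general type.

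\begin{lemma}\label{Balanced}
There is $c_1=c_1(n)$ such that $w(V)\leqslant c_1\eps(V)$ whenever $V$ is primitive.
\end{lemma}

\begin{proof}
Put $r_i=\vartheta^iw(V)$, where $\vartheta=\vartheta(n)<2^{-n}$ is small, and suppose that $\eps(V)<r_n$. We construct fibres $V=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_n$ of intrinsic fibrations through a very general point, all containing the $r_n$-curves at this point. This is absurd for reasons of dimension.

Let $Y_i$ denote the normalization of a component of the preimage of $Z_i$. We require that $w(Z_i)>2^nr_{i+1}$ and that
$$K_{Y_i}+\Theta_i\sim_\QQ\delta_iL,\qquad\Theta_i\geqslant0,\qquad0\leqslant\delta_i\leqslant i(n+1)/r_i.$$
This holds for $i=0$. Given $Z_{i-1}$, Lemma \ref{Gap} with $r=r_i$ gives $Z_i$ and a linear system. Pull this system back to $Y_{i-1}$. A component of the preimage of $Z_i$ contains a very general point, where $Y_{i-1}$ is smooth and $\Theta_{i-1}$ is absent. It is a component of the base locus, and the log canonical threshold of the system at its generic point is at most $n/(mr_i)$. So it is a log canonical centre of $(Y_{i-1},\Theta_{i-1}+D)$, the only one near its generic point, for some effective $D\sim_\QQ\alpha L$ with $\alpha\leqslant n/r_i$. After tie breaking, Kawamata's subadjunction \cite[Theorem 8.6.1]{Kol07} writes the restriction of $K_{Y_{i-1}}+\Theta_{i-1}+D+\eta L$ to $Y_i$ as $K_{Y_i}+\Theta_i$ with $\Theta_i\geqslant0$, for any small rational $\eta>0$. This gives $\delta_i$.

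Let $d=\dim Z_i$, and let $H_i$ be the Galois group of $Y_i\to Z_i$. By primitivity $Y_i$ is of general type, so \eqref{HMX} gives
$$|H_i|\leqslant c(d)\vol(Y_i)\leqslant c(d)\,|H_i|\,\delta_i^d\,w(Z_i)^d.$$
Thus $w(Z_i)/r_i$ is bounded below by a positive constant depending only on $n$. For small $\vartheta$ we get $w(Z_i)>2^nr_{i+1}$.
\end{proof}

\begin{lemma}\label{Sections}
There is $m_1$ such that for all $m\geqslant m_1$ and all bundles $\mathscr E=\mathrm{Sym}^i((\Omega^1)^{\oplus l})$ on $Y_{\mathrm{reg}}$, with any $H$-linearization,
$$\dim H^0(Y_{\mathrm{reg}},\mathscr E(mL))^H\leqslant2\rk\mathscr E\cdot(m\,w(V))^n.$$
\end{lemma}

\begin{proof}
Fix a general complete intersection curve $C\subset Y_{\mathrm{reg}}$ of divisors in $|aL|$, with $a\gg0$. By Miyaoka's theorem \cite{Miy87}, $\Omega^1_Y|_C$ is nef, and it has degree zero. So $\mathscr E|_C$ has no line subbundle of positive degree. Hence $h^0(C,\mathscr E(bL))$ vanishes for $b<0$, and is at most $\rk\mathscr E\cdot(bL\cdot C+1)$ for $b\geqslant0$. The conormal bundle of $C$ is $\OO_C(-aL)^{\oplus(n-1)}$. Filtering by the order of vanishing along $C$, we get
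$$h^0(Y_{\mathrm{reg}},\mathscr E(mL))\leqslant\rk\mathscr E\cdot(m/a+1)^{n-1}\bigl(ma^{n-1}(L^n\cdot Y)+1\bigr).$$
Choose $m_0$ such that $H^0(Y,m_0L)$ contains every character of $H$. Multiplication by eigensections embeds $|H|$ copies of the invariant sections of $\mathscr E(mL)$ into the sections of $\mathscr E((m+m_0)L)$. It remains to note that $L^n\cdot Y\leqslant|H|\,w(V)^n$.
\end{proof}

Let $V_t=Y^t/H$ be the quotient by the diagonal action. It is finite over $V^t$, and we polarize it by the sum $L_t$ of the pullbacks of $L$.

\begin{proposition}\label{Diagonal}
For $t\geqslant2$ we have $\eps(V_t)\leqslant11nt^2w(V)$.
\end{proposition}

\begin{proof}
Put $w=w(V)$ and suppose that $11nt^2w<R<\eps(V_t)$ with $R$ rational. Let $m$ be large and divisible, let $j=Rm$, and let $\rho$ be the number of monomials of degree less than $j$ in $tn$ variables. There are $H$-invariant sections $s_1,\dots,s_\rho$ of $mL_t$ on $Y^t$ whose jets of order $j-1$ at a general point are independent. The determinant of these jets is a nonzero section $\sigma$ of $\rho mL_t+bK_{Y^t}$ on the smooth locus, for some $b$.

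Let $y\in Y$ be very general and let $p=(h_1y,\dots,h_ty)$ with $h_i\in H$. The point $p$ lies on the copy $\{(h_1y',\dots,h_ty')\}$ of $Y_{\mathrm{reg}}$. As $H$ is abelian, this copy is invariant, and $H$ acts on it as on $Y$. Its conormal bundle is $(\Omega^1)^{\oplus(t-1)}$, and $L_t$ restricts to $tL$. Put $j'=j+j/t$. By Lemma \ref{Sections}, vanishing to order $j'$ along this copy imposes at most
$$2(tmw)^n\binom{j'-1+(t-1)n}{(t-1)n}$$
conditions on invariant sections. As $m\to\infty$, the ratio of this number to $\rho$ tends to
$$2\Bigl(1+\frac1t\Bigr)^{(t-1)n}\frac{(tn)!}{(tn-n)!}\Bigl(\frac{tw}R\Bigr)^n\leqslant2\Bigl(\frac{\exp(1)\,nt^2w}R\Bigr)^n<\frac12.$$
So after a linear change of the $s_i$, at least half of them vanish to order $j'$ at $p$. Their derivatives of order less than $j$ vanish to order at least $j/t$. Hence $\ord_p\sigma\geqslant\rho j/(2t)$ for all $p\in(Hy)^t$.

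Since $K_Y\sim_\QQ0$, a power of $\sigma$ is a section of a multiple of $L_t$. Its norm is a nonzero section of some $m'L_t$ on $V^t$, of order at least $m'R/(2t)$ at $(v,\dots,v)$, where $v$ is the image of $y$. On the other hand, $H^0(V,m'L)$ injects into the jets of order at most $m'w$ at $v$. By the K\"unneth formula, the order at $(v,\dots,v)$ is at most $tm'w$. Thus $R\leqslant2t^2w$, a contradiction.
\end{proof}

\begin{theorem}\label{Primitive}
Suppose that $q(Y)=0$ and that both $Y$ and $V=Y/H$ are primitive. Then $|H|$ is bounded in terms of $n$.
\end{theorem}

\begin{proof}
Put $w=w(V)$. Lemma \ref{Balanced} gives
$$\eps(V)\geqslant w/c_1,\qquad\eps(Y)\geqslant(L^n\cdot Y)^{1/n}/c_1\geqslant|H|^{1/n}w/c_1^2.$$
Fix an integer $T=T(n)$ with $2^{(T-1)/n-1}>(12\cdot2^nnT^2c_1)^n$, and put $r=12nT^2w$. For $2\leqslant t\leqslant T$ let $F_t\subset V_t$ be the $r$-leaf through the image of a very general point of $Y^T$, and let $d_t=\dim F_t$. By Proposition \ref{Diagonal} and Corollary \ref{Leaves}, $F_{t+1}$ maps into $F_t$, and
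\begin{equation}\label{LeafDegree}
d_t\geqslant1,\qquad L_t^{d_t}\cdot F_t\leqslant(2^{d_t}r)^{d_t}.
\end{equation}

Let $e$ be the dimension of the image of $F_t$ under one of the $t$ projections $V_t\to V$. The general fibre of this projection is $Y^{t-1}$. Projecting curves to the factors shows that $\eps(Y^{t-1})\geqslant\eps(Y)$. Therefore
$$L_t^{d_t}\cdot F_t\geqslant L^e\cdot L_t^{d_t-e}\cdot F_t\geqslant\eps(V)^e\eps(Y)^{d_t-e}.$$
If $e<d_t$, comparison with \eqref{LeafDegree} bounds $|H|$, as $d_t\leqslant Tn$. So assume that all projections of all $F_t$ are generically finite onto their images. We derive a contradiction.

Now $n\geqslant d_2\geqslant\dots\geqslant d_T\geqslant1$. So $d_t$ has a constant value $d$ for at least $(T-1)/n$ consecutive indices. For these, $L_t^d\cdot F_t$ lies between $(w/c_1)^d$ and $(2^nr)^d$, and at each step it is multiplied by at least the degree of $F_{t+1}\to F_t$. By the choice of $T$, some map $F_{t+1}\to F_t$ is birational.

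Let $Q$ and $Q'$ be the spaces of $r$-leaves of $V_{t+1}$ and $V_t$. Then $V_{t+1}$ is birational to the main component of $V_t\times_{Q'}Q$. So for general $a\in Y^t$ the map $\phi\colon Y^t\times Y\dashrightarrow Q$ restricts to a birational map $\phi_a$ from $\{a\}\times Y$ onto a fibre of $Q\dashrightarrow Q'$. Let $a$ vary in a component $\widetilde F$ of the preimage of $F_t$. This fibre then stays fixed, and we get an algebraic family $\phi_{a_0}^{-1}\circ\phi_a$ in $\Bir(Y)$.

Since $Y$ is non-uniruled and $q(Y)=0$, the group $\Bir(Y)$ is countable \cite{Han88}. So $\phi_a$ does not depend on $a\in\widetilde F$. Thus the leaf $F_{t+1}$ is the image of some $\widetilde F\times\{y\}$, and the last projection contracts it to a point. This is the required contradiction.
\end{proof}

\section{The main results}

We first isolate the inductive step.

\begin{proposition}\label{Step}
Let $X$ be a compact K\"ahler manifold of dimension $n>0$ without quotients of general type, and let $G\subset\Bim(X)$ be finite. Then $G$ acts by bimeromorphic maps on a compact K\"ahler manifold $B$ of smaller dimension without quotients of general type, with a kernel $G_0$ satisfying one of the following.
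\begin{enumerate}
\item[(a)] $G_0$ has an abelian subgroup $A$ of bounded index and bounded rank, which is normal in $G$ and whose centralizer in $G$ has bounded index.
\item[(b)] Every abelian subgroup of $G_0$ which is normal in $G$ has bounded order.
\end{enumerate}
If $X$ is non-uniruled and $q(X)=0$, then we can arrange that \textup{(b)} holds and $q(B)=0$.
\end{proposition}

\begin{proof}
In each case $B$ will be a resolution of the base of a fibration.

Let $X$ be uniruled, and let $f\colon X'\to B$ be as in Corollary \ref{GMMP}(1), with general fibre $F$. By \cite{Bir21} there is a bounded $m$ such that $-mK_F$ is very ample and $N=h^0(F,-mK_F)$ is bounded. So $G_0\subset\mathrm{GL}_N(\CC)$, and by Jordan's theorem $G_0$ has a characteristic abelian subgroup $A$ of bounded index. At most $N$ characters of $A$ occur in the torsion-free sheaf $f_*\OO(-mK_{X'})$. They generate the character group, and $G$ permutes them. So the centralizer of $A$ has index at most $N!$, and (a) holds.

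Let $X$ be non-uniruled. Replace it by the projective manifold of Proposition \ref{Approx}. It has equivariant fibrations whose general fibre is non-uniruled, of positive dimension and not of general type. Choose one, $X\dashrightarrow B$, with fibres of the least dimension. By Corollary \ref{GMMP}(2) and Remark \ref{Relative}, we may assume that $X$ is canonical and $K_X$ is semiample over $B$. By minimality, the relative Iitaka fibration has the same general fibres as $X\to B$. So, with $K=\CC(B)$, the geometric generic fibre $Y$ is a Calabi--Yau variety over $\overline K\simeq\CC$.

The elements of $G$, together with all extensions to $\overline K$ of their actions on $K$, form a group $\Sigma$ of automorphisms of the scheme $Y$. It contains $\mathrm{Gal}(\overline K/K)$. By Galois descent, a $\Sigma$-invariant fibration of $Y$ comes from a $G$-equivariant fibration of $X$. Its general fibres are non-uniruled, since $Y$ is. So minimality gives:
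\begin{itemize}
\item[$(*)$] if the general fibre $Z$ of a $\Sigma$-invariant fibration of $Y$ has $0<\dim Z<\dim Y$, then $Z$ is of general type.
\end{itemize}

Suppose that $q(Y)=0$. Let $H\subset G_0$ be abelian and normal in $G$, and let $L$ come from an ample line bundle on $X/G$. Then $\Sigma$ acts on $Y$ and on $Y/H$, preserving $L$. By $(*)$ both are primitive, and Theorem \ref{Primitive} gives (b).

Suppose that $q(Y)>0$. The Albanese map of $Y$ is a fibration \cite{Kaw81}. It is $\Sigma$-invariant and has Calabi--Yau general fibres, so it is birational by $(*)$. It is an isomorphism, because $K_Y\sim_\QQ0$. Thus the generic fibre is a torsor under an abelian variety $J$ over $K$. By Minkowski's theorem the translations have bounded index in $G_0$. By Theorem \ref{Torsion}, so does $A=G_0\cap J_0$. The group $G$ acts on $J$ by conjugation and preserves $J_0$. Homomorphisms of constant abelian varieties are constant, so $G$ acts on $A$ through a finite subgroup of $\mathrm{GL}(H_1(J_0,\ZZ))$. This subgroup has bounded order, and (a) holds.

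Finally, the generic fibre admits a finite $K$-morphism onto $J$, and $J$ maps onto $J_0$. So if $q(X)=0$, then $J_0=0$, the order of $G_0$ is bounded, and (b) holds. Clearly $q(B)=0$ whenever $q(X)=0$.
\end{proof}

\begin{theorem}\label{Uniform}
Let $X$ be a compact K\"ahler manifold of dimension $n$ without quotients of general type. Then every finite $G\subset\Bim(X)$ has bounded rank, and has a characteristic nilpotent subgroup of class at most $n$ and bounded index.
\end{theorem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. In Proposition \ref{Step}, the inductive hypothesis applies to $G/G_0$.

If $G$ is abelian, then $G_0$ has bounded rank in both cases (a) and (b), and hence so does $G$. It follows that every finite subgroup of $\Bim(X)$ has bounded rank.

Let $G$ be solvable. In case (b), the order of $G_0$ is bounded by Lemma \ref{Critical}, so (a) holds with $A$ trivial. Lemma \ref{Extension} gives a nilpotent subgroup of class at most $n$ and bounded index.

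For arbitrary $G$, the solvable radical has bounded index by Lemma \ref{Solvable}, and we apply the previous case to it. As the rank is bounded, the subgroup can be made characteristic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $G\subset\Bim(X)$ be finite. We may assume that $X$ is smooth, and that the action and the map $X\to S(X)$ are holomorphic. The image of $G$ in $\Bir(S(X))$ is bounded by \eqref{HMX}. The kernel acts faithfully on a very general fibre, which has dimension $n-\dim S(X)$ and no quotient of general type. Apply Theorem \ref{Uniform} to the kernel. The resulting subgroup is characteristic in the kernel, hence normal in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Three}]
Since $q(X)=0$, the variety $S(X)$ is not a curve. If $\dim S(X)\geqslant2$, the subgroup of Theorem \ref{Main} is abelian. Let $S(X)$ be a point. By Theorem \ref{Uniform} it suffices to find an abelian subgroup of bounded index in a solvable $G$.

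We do this by induction for all manifolds with $q=0$ and no quotient of general type which are non-uniruled threefolds or have dimension at most two. If such a manifold is uniruled, it is a rational curve or surface, and we use \cite{Ser09}. Otherwise Proposition \ref{Step}(b) and Lemma \ref{Critical} bound $|G_0|$. The inductive hypothesis applies to $G/G_0$, and we conclude by Lemma \ref{Extension} with $A$ trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Pi}]
Every finite quotient of $\pi_1(X)$ acts faithfully on a finite \'etale cover, so Theorem \ref{Main} applies to it. The group $\pi_1(X)$ has finitely many subgroups of index at most $c(n)$. Hence one of them has nilpotent image of class at most $n$ in every finite quotient.
\end{proof}

We finish by showing that Theorem \ref{Main} is sharp.

\begin{example}\label{Sharp}
Let $p>n$ be a prime, let $M=\mathbb F_p[T]/(T^n)$, and let $G=M\rtimes\ZZ/p$, where a generator of $\ZZ/p$ acts by $1+T$. The $p$-group $G$ has class $n$, is generated by two elements, and satisfies $[G,G]=TM$. So there is a connected Galois $G$-cover $C$ of an elliptic curve, branched over at most one point, with inertia generated by a commutator. The curves $C/TM$ and $C/M$ are unramified over the base, hence elliptic. For $1\leqslant k\leqslant n$ put
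$$M_k=\Bigl\{(m_1,\dots,m_k)\in M^k\Bigm|\sum_iT^{i-1}m_i\in T^kM\Bigr\},\qquad X_k=C^k/M_k.$$
The projection $M_k\to M_{k-1}$ is surjective with kernel $TM$. So $X_1$ and the general fibres of $X_k\to X_{k-1}$ are isomorphic to $C/TM$. By Lemma \ref{Factor}, $X_n$ has no quotient of general type. It is finite over the abelian variety $(C/M)^n$, so it is not uniruled.

The group $M^n\rtimes\ZZ/p$, with $\ZZ/p$ acting diagonally, acts faithfully on $C^n$. Its subgroup $M_n$ is normal with quotient $G$, so $G$ acts faithfully on $X_n$. Every proper subgroup of $G$ has index at least $p$, and $p$ is arbitrarily large. Thus the class $n$ cannot be lowered. Products with a fixed variety of general type show the same for every value of $\dim S(X)$. For $n=3$ we see that Theorem \ref{Three} fails without the assumption $q(X)=0$.
\end{example}

\begin{remark}\label{Other}
Infinitely many simple groups $\mathrm{PSL}_2(q)$ act on curves attaining the Hurwitz bound. The products of these curves with a fixed abelian variety show that the linear dependence on $\vol(S(X))$ is optimal.

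The K\"ahler assumption is needed already in dimension three. If $\Gamma\subset\mathrm{SL}_2(\CC)$ is a cocompact lattice, all finite \'etale covers of $\mathrm{SL}_2(\CC)/\Gamma$ have algebraic dimension zero. But $\Gamma$ is residually finite and not virtually nilpotent. So Corollary \ref{Pi}, and with it Theorem \ref{Main}, fails for these manifolds.
\end{remark}

\end{document}
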